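\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\tp}[1]{{}^t\!#1}
\newcommand{\tG}{\widetilde G}
\newcommand{\bn}{\mathbf n}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}

\begin{document}
\title[Smooth transfer of Kloosterman integrals: the metaplectic case]{Smooth transfer of Kloosterman integrals for orthogonal periods: the metaplectic case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a non-archimedean local field of characteristic different from $2$. We prove smooth transfer for the relative trace formula of Jacquet and Mao, which compares orthogonal periods on $\mathrm{GL}_n$ with Whittaker coefficients on its metaplectic double cover. The result holds in both directions, for every $n$ and every residue characteristic. It includes the singular orbits, with explicit transfer factors. Descent along the relevant Bruhat cells reduces the problem to the smallest cell. To reach that cell we construct an operator on metaplectic Whittaker functions that takes the place of the Fourier transform. It is an integral over a space that is not a torus, and we control it by separating out a toric coordinate, a step with an analogue in the work of Deng and She on the stability of $\gamma$-factors.
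\end{abstract}
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field of characteristic different from $2$, and let $\psi$ be a non-trivial additive character of $F$. Let $U=U_n$ and $A_n$ be the upper unitriangular and diagonal subgroups of $G_n=\mathrm{GL}_n(F)$, and put $\theta(u)=\psi(\sum_i u_{i,i+1})$ for $u\in U$. Let $S_n\subset G_n$ be the set of symmetric matrices, and let $\tG_n$ be the metaplectic double cover of $G_n$. For $\Phi\in C_c^\infty(S_n)$, a genuine $f\in C_c^\infty(\tG_n)$ and $a\in A_n$, one has the Kloosterman integrals
\[
I(a,\Phi)=\int_U\Phi(\tp u\,a\,u)\,\theta(u)^2\,du,\qquad
J(a,f)=\int_{U\times U}f(\tp u_1\,\tilde a\,u_2)\,\theta(u_1u_2)\,du_1du_2 .
\]
Here $\tilde a$ is a lift of $a$, specified in Section 2.

These are the regular local terms of two relative trace formulas. Jacquet \cite{Jac91} conjectured that orthogonal periods of cusp forms on $\mathrm{GL}_n$ detect the image of the metaplectic correspondence, and he proposed to prove this by comparing the two formulas. The comparison needs a fundamental lemma at almost all places. At the remaining places it needs \emph{smooth transfer}: up to a transfer factor, the two families of integrals should give the same space of functions.

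The case $n=2$ goes back to Jacquet \cite{Jac87}. The fundamental lemma for the unit element was proved by Mao \cite{Mao98} for $n=3$. Do proved it for all $n$, first in positive characteristic \cite{Do15} and then in characteristic zero for large residue characteristic \cite{Do20}. To our knowledge smooth transfer has been available only for $n\le3$, where the germs of both sides can be computed by hand; we understand that Do has treated $n=3$ in this way. For Hermitian matrices and the \emph{linear} group, Jacquet \cite{Jac03} proved smooth transfer in every rank, using the Fourier transform on the two ambient vector spaces. Offen \cite{Off05} obtained the corresponding Fourier inversion formula for symmetric matrices. On the metaplectic side, however, there is no ambient vector space.

In this paper we prove smooth transfer in general. Let $(\cdot,\cdot)$ be the quadratic Hilbert symbol, let $\gamma$ be the Weil index, and put $\mu(x)=\gamma(x)/\gamma(1)$. Let $\Delta_i$ be the $i$-th leading principal minor. For $a\in A_n$ define
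\begin{equation}\label{tau}
\tau(a)=\prod_{i=1}^n\bigl(|a_i|^{1/2}\mu(a_i)\bigr)^{-(n-i)}
=|\Delta_1(a)\cdots\Delta_{n-1}(a)|^{-1/2}\prod_{n-j\ \mathrm{odd}}(-1,\Delta_j(a))\,\mu(a_j).
\end{equation}
The second expression has the shape of the factor in the fundamental lemma. The singular terms of the trace formulas are indexed by the \emph{relevant} matrices $r$. In Section 4 we define $I(r,\Phi)$, $J(r,f)$ and an explicit factor $\tau(r)$ for all of them.

\begin{thm}\label{main}
Let $n\ge1$.
\begin{enumerate}
\item For every $\Phi\in C_c^\infty(S_n)$ there is a genuine $f\in C_c^\infty(\tG_n)$ such that
\begin{equation}\label{match}
J(a,f)=\tau(a)\,I(a,\Phi)\qquad\text{for all }a\in A_n .
\end{equation}
Conversely, for every genuine $f$ there is a $\Phi$ satisfying \eqref{match}.
\item If \eqref{match} holds, then $J(r,f)=\tau(r)I(r,\Phi)$ for every relevant $r$.
\end{enumerate}
\end{thm}

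\begin{cor}\label{cor}
On both sides, a test function whose regular Kloosterman integrals vanish is annihilated by every equivariant distribution. The relation \eqref{match} defines an isomorphism between the $(U,\theta^{-2})$-coinvariants of $C_c^\infty(S_n)$ and the $(U\times U,\theta^{-1}\otimes\theta^{-1})$-coinvariants of the genuine part of $C_c^\infty(\tG_n)$.
\end{cor}

Our method is related to the proof of stability of $\gamma$-factors by Deng and She \cite{DS23}, which builds on \cite{CST17} and on the germ expansions of Jacquet and Ye \cite{JY96}; see \cite{CCL26} for such expansions on split linear groups. We use two ideas that have counterparts in \cite{DS23}. The first is to expand along the relevant Bruhat cells and descend to Levi subgroups, which isolates the smallest cell. The second is to treat a Bessel integral over a non-toric space by separating a toric coordinate, along which smoothness forces oscillating terms to vanish. The use of a Fourier transform to pass between the smallest cell and the others is due to Jacquet \cite{Jac03}.

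Two steps are new. First, in a proof of stability the contribution of the smallest cell cancels between two representations of one group. Here it must be matched between two different spaces. For this we attach an operator $\cK$ to one relevant cell of $\tG_n$ and prove that it preserves compact supports (Proposition \ref{toric}). On the linear group, $\cK$ would be convolution with $\psi(\tr g)$, written in the Whittaker model. Second, we compute the action of $\cK$ on Kloosterman integrals. The Hilbert symbols produced by the cover agree with the Weil indices produced by Gaussian integrals on $S_n$, up to $\tau$ and invariants of quadratic forms (Proposition \ref{compare}). No germ has to be evaluated.

We do not treat archimedean fields or the fundamental lemma for the full Hecke algebra. In particular we do not claim Jacquet's global conjecture.

\section{Construction of the orbital integrals}

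The measure on $F$ is self-dual for $\psi$, and $F^\times$ carries its restriction. Unipotent groups and affine spaces of matrices carry the product measure in their free entries. For symmetric matrices these are the entries $X_{ij}$ with $i\le j$. The letter $\varphi$ always denotes an element of $C_c^\infty(F^\times)$.

\subsection{Weil indices}
We recall the following from \cite{Weil}. For $A\in S_k$, a row vector $c\in F^k$, and every sufficiently large lattice $L\subset F^k$,
\begin{equation}\label{gauss}
\int_L\psi(yA\,\tp y+2y\,\tp c)\,dy=\gamma(A)\,|\det(2A)|^{-1/2}\,\psi(-cA^{-1}\,\tp c).
\end{equation}
The root of unity $\gamma(A)$ depends only on the isometry class of $A$, and it is multiplicative for orthogonal sums. Moreover $\mu(xy)=\mu(x)\mu(y)(x,y)$, so that $\mu(x)^2=(-1,x)$. For $X\in S_n$ put
\[
\Gamma(X)=\gamma(X)\gamma(1)^{-n},\qquad H(X)=\Gamma(X)/\mu(\det X).
\]
These functions are locally constant and invariant under $X\mapsto\tp gXg$. For $a\in A_n$ we have $\Gamma(a)=\prod_i\mu(a_i)$ and $H(a)=\prod_{i<j}(a_i,a_j)$.

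\subsection{The cover}
Take a large special linear group, with rows indexed by $0,1,2,\dots$, and its Matsumoto double cover \cite{Mat69}, \cite[\S\S9--12]{Mil}. Let $x_{ij}(t)$ be the Steinberg generators of the cover, and put
\[
w_{ij}(t)=x_{ij}(t)x_{ji}(-t^{-1})x_{ij}(t)=w_{ji}(-t^{-1}),\qquad h_{ij}(t)=w_{ij}(t)w_{ij}(-1).
\]
Then $h_{ij}(a)h_{ij}(b)=(a,b)h_{ij}(ab)$. Embed $G_n$ in the rows and columns $1,\dots,n$, with $\det^{-1}$ in position $(0,0)$, and let $\tG_n$ be its preimage. A function on $\tG_n$ is \emph{genuine} if it is odd under the central subgroup $\{\pm1\}$. Matrix entries and determinants of elements of $\tG_n$ are those of their images in $G_n$.

This group is one of the two double covers of \cite{KP84}. The cocycle of the other differs by $(\det g,\det g')$. This does not affect multiplication by unipotent elements, so Theorem \ref{main} applies to both.

A unipotent matrix has a unique unipotent square root. We identify the matrix with the square of either lift of that root. This identification gives $x_{ij}(t)$ on root subgroups, and it splits the cover over $U$ and $\bar U=\tp U$. It commutes with conjugation, so \emph{conjugates of unipotent elements can be computed with matrices}.

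Put $e_i(a)=h_{i0}(a)$, which lifts the diagonal matrix with $a$ in position $i$, and put $s_i=w_{i,i+1}(-1)$. For distinct $i,j\ge1$,
\begin{equation}\label{rel}
\begin{aligned}
e_i(a)e_i(b)&=(a,b)\,e_i(ab), & e_i(a)e_j(b)&=(a,b)\,e_j(b)e_i(a),\\
h_{ij}(a)&=e_j(a)^{-1}e_i(a), & s_i^{-1}e_i(a)s_i&=(-1,a)\,e_{i+1}(a).
\end{aligned}
\end{equation}
The first three relations are in \cite[\S9]{Mil}. For the fourth, conjugation by $s_i^{-1}$ sends $x_{i0}(t)$ and $x_{0i}(t)$ to $x_{i+1,0}(-t)$ and $x_{0,i+1}(-t)$. It therefore sends $e_i(a)$ to $e_{i+1}(-a)e_{i+1}(-1)^{-1}$. The lift in the definition of $J$ is
\[
\tilde a=e_1(a_1)e_2(a_2)\cdots e_n(a_n).
\]
Shifting the positive indices identifies the preimage of a diagonal block of size $m$ with $\tG_m$. If $g$ and $g'$ lie over disjoint blocks, then $gg'=(\det g,\det g')\,g'g$. This follows from \eqref{rel} by checking on generators.

\subsection{Whittaker functions}
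Let $\cW_n$ be the space of genuine locally constant functions $W$ on $\tG_n$ which satisfy $W(gu)=\theta(u)^{-1}W(g)$ for $u\in U$ and have compact support modulo $U$. The map
\[
f\longmapsto W_f,\qquad W_f(g)=\int_Uf(gu)\theta(u)\,du,
\]
sends the genuine part of $C_c^\infty(\tG_n)$ onto $\cW_n$. All the integrals $J$ factor through this map, and we also write $J(\cdot,W_f)$ for $J(\cdot,f)$. Every orbit lies in a level set of $\det$. Hence $I$ and $J$ are also defined for functions whose product with each $\varphi(\det)$ is a test function.

\section{A Bruhat decomposition}

For $v\in F^{n-1}$ let $\bn(v)\in U$ be the matrix with first row $(1,v)$ and no other off-diagonal entries. Put $\bar\bn(v)=\tp\bn(v)$. Define
\[
\eta(d)=s_1s_2\cdots s_{n-1}e_n(d),\qquad \kappa(v,d)=\bn(v)\eta(d)\qquad(d\in F^\times).
\]
The matrix of $\kappa(v,d)$ is
\[
\begin{bmatrix}v&(-1)^{n-1}d\\ I_{n-1}&0\end{bmatrix}.
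\]
Its determinant is $d$. Its trace is $v_1$ if $n\ge2$, and $d$ if $n=1$. We write $\bn'$, $\eta'$, $\kappa'$ for the same objects in the block with indices $2,\dots,n$.

\begin{lem}\label{bruhat}
Let $n\ge2$ and $v=(t,v'')$ with $t\ne0$. Put $v'=-v''/t$ and $d'=d/t$. Then
\[
\kappa(v,d)=\bigl(t,(-1)^{n-1}d'\bigr)\;x_{21}(t^{-1})\,e_1(t)\,\kappa'(v',d')\,u,
\]
where $u\in U$ satisfies $\theta(u)=\psi(-\tr\kappa'(v',d'))$.
\end{lem}

\begin{proof}
From $w_{12}(t)=w_{21}(-t^{-1})$ we get $x_{12}(t)=x_{21}(t^{-1})w_{12}(t)x_{21}(t^{-1})$. Hence
\[
x_{12}(t)s_1=x_{21}(t^{-1})\,h_{12}(t)\,x_{12}(-t^{-1}).
\]
We also have $\bn(0,v'')s_1=s_1\bn'(-v'')$ and $\eta(d)=s_1\eta'(d)$. With $k=\kappa'(-v'',d)$ this gives
\[
\kappa(v,d)=x_{21}(t^{-1})\,h_{12}(t)\,k\,u,\qquad u=k^{-1}x_{12}(-t^{-1})k\in U .
\]
The only non-zero superdiagonal entry of $u$ can be $u_{12}$, which is $-t^{-1}$ times the top left entry of the block $k$. So $u_{12}=-t^{-1}\tr k=-\tr\kappa'(v',d')$.

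By \eqref{rel} we have $h_{12}(t)=(-1,t)\,e_1(t)e_2(t)^{-1}$, and
\begin{align*}
e_2(t)^{-1}k&=\bn'(v')\,e_2(t)^{-1}s_2\cdots s_{n-1}e_n(d)\\
&=(-1,t)^{n-2}\,\bn'(v')\,s_2\cdots s_{n-1}\,e_n(t)^{-1}e_n(d)
=(-1,t)^{n-2}(t,d')\,\kappa'(v',d').
\end{align*}
Multiplying the signs proves the lemma.
\end{proof}

\section{The relevant orbits and their invariant measures}

Let $w_m$ be the antidiagonal permutation matrix of size $m$. A matrix is \emph{relevant} if it has the form
\[
r=\diag(z_1w_{n_1},\dots,z_kw_{n_k}),\qquad z_j\in F^\times,\quad n_1+\dots+n_k=n .
\]
For such $r$ and $1\le i\le n$, we have $\Delta_i(r)\neq0$ exactly when $i$ is a partial sum $n_1+\dots+n_j$.

Every double coset in $\bar U\backslash G_n/U$ contains a unique monomial matrix. So does every orbit of $U$ on $S_n$. Indeed, if $X_{1j}$ is the first non-zero entry in the first row of $X\in S_n$, we use it to clear the rows and columns $1$ and $j$, and proceed by induction. Clearing $X_{jj}$ for $j>1$ uses $2\ne0$. Uniqueness follows from uniqueness in $G_n$. In particular the orbit of $w_m$ in $S_m$ is the affine space
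\[
\cO_m=\{X\in S_m:\ X_{ij}=0\text{ for }i+j\le m,\quad X_{ij}=1\text{ for }i+j=m+1\}.
\]
Its measure is $U_m$-invariant. The function $\chi(X)=\psi(\sum_{i+j=m+2}X_{ij})$, with the sum over ordered pairs, satisfies $\chi(\tp uXu)=\theta(u)^2\chi(X)$ on $\cO_m$.

We lift $zw_m$ to $\tG_m$ by
\begin{equation}\label{rho}
\rho_1(z)=e_1(z),\qquad \rho_m(z)=\rho_{m-1}(z)\,e_m\bigl((-1)^{m-1}z\bigr)\,(s_1\cdots s_{m-1})^{-1}.
\end{equation}
Let $\tilde r$ be the product, from left to right, of the elements $\rho_{n_j}(z_j)$ placed in their blocks. Let $V\subset U$ be the unipotent radical of the standard parabolic subgroup of type $(n_1,\dots,n_k)$. Define
\begin{align*}
I(r,\Phi)&=\int_V\int_{\cO_{n_1}\times\dots\times\cO_{n_k}}\Phi\bigl(\tp v\diag(z_1X_1,\dots,z_kX_k)v\bigr)\,\theta(v)^2\prod_j\chi(X_j)\,dX\,dv,\\
J(r,f)&=\int_VW_f(\tp v\,\tilde r)\,\theta(v)\,dv .
\end{align*}
Each is an integral over the closed orbit of $r$. For $k=n$ we recover the integrals of the introduction.

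The transfer factor is
\[
\tau(r)=\prod_{j=1}^k\tau_{n_j}(z_j)\,\bigl(|\det(z_jw_{n_j})|^{1/2}\,\Gamma(z_jw_{n_j})\bigr)^{-(n_{j+1}+\dots+n_k)} .
\]
Here $\tau_1=1$ and, with $c=\det(zw_{m-1})$,
\begin{equation}\label{taum}
\tau_m(z)=\tau_{m-1}(z)\,|c|^{-1/2}\,|2|^{-\lfloor m/2\rfloor/2}\,\gamma(1)^{-m(m-1)/2}\,\gamma(zw_m)^{m-1}\,\mu(c)^{-1}\bigl((-1)^{m-1}z,c\bigr).
\end{equation}
For example, $\tau_2(z)=|2z|^{-1/2}\gamma(z)^{-1}$. On $A_n$ we recover \eqref{tau}. The factor $\tau(r)$ is a product of absolute values, Weil indices and Hilbert symbols, so it satisfies the product formula over a global field. If $r'$ and $r''$ are relevant of sizes $i$ and $n-i$, then
\begin{equation}\label{taumult}
\tau(\diag(r',r''))=\tau(r')\,\tau(r'')\,\bigl(|\det r'|^{1/2}\Gamma(r')\bigr)^{-(n-i)} .
\end{equation}

A distribution $T$ on $S_n$ is \emph{equivariant} if $T(\Phi(\tp u\cdot u))=\theta(u)^{-2}T(\Phi)$. A linear form $T$ on genuine test functions is \emph{equivariant} if $T(f(\tp u_1\cdot u_2))=\theta(u_1u_2)^{-1}T(f)$. The forms $I(r,\cdot)$ and $J(r,\cdot)$ are equivariant.

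\begin{lem}\label{local}
Let $Y\subset S_n$ be closed and $U$-stable.
\begin{enumerate}
\item Suppose that $Y$ lies in one fibre of $(\Delta_1,\dots,\Delta_n)$. Then $Y$ contains finitely many relevant $r$, and the corresponding $I(r,\cdot)$ span the equivariant distributions supported on $Y$.
\item In general, if $I(r,\Phi)=0$ for all relevant $r\in Y$, then every equivariant distribution supported on $Y$ annihilates $\Phi$.
\end{enumerate}
The same holds for genuine functions on $\tG_n$ and closed $\bar U\times U$-stable subsets of $G_n$.
\end{lem}

\begin{proof}
An orbit carries at most one equivariant distribution up to scalars, and it carries none unless the character is trivial on the stabilizer. We claim that this condition forces the monomial representative $m$ to be relevant.

Consider $G_n$ first. The stabilizer of $m$ also fixes both lifts of $m$. Let the non-zero entries of $m$ be $m_{\pi(j),j}$. If $\pi(j)>\pi(j+1)$, then $mx_{j,j+1}(t)m^{-1}\in\bar U$, which gives a one-parameter subgroup of the stabilizer. The character is trivial on it only if $\pi(j)=\pi(j+1)+1$ and $m_{\pi(j),j}=m_{\pi(j+1),j+1}$. If this holds at every descent of $\pi$, then $m$ is relevant.

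Now let $m$ be symmetric and not relevant. Write $\lambda$ for the sum of the superdiagonal entries. The one-parameter subgroup above gives strictly upper triangular $X_1,X_2$ with $\tp X_1m+mX_2=0$ and $\lambda(X_1+X_2)\neq0$. Then $X=X_1+X_2$ satisfies $\tp Xm+mX=0$. So $u=(1+tX)(1-tX)^{-1}$ fixes $m$, and $\theta(u)^2=\psi(4t\lambda(X))$ is not identically $1$. This proves the claim.

A fibre of $(\Delta_1,\dots,\Delta_n)$ determines the $n_j$ and the $z_j^{n_j}$. It therefore contains finitely many relevant orbits, and these are closed. By \cite[6.9, 6.15]{BZ}, an algebraic action none of whose orbits carries an equivariant distribution admits no non-zero equivariant distribution. Applying this to the complement of the relevant orbits gives (1).

Bernstein's localization principle \cite[1.4]{Ber84} states that the equivariant distributions supported on single fibres of a continuous invariant map span a weakly dense subspace of all equivariant distributions. Thus (2) follows from (1).
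\end{proof}

\section{Two operators and their kernels}

For $\Phi\in C_c^\infty(S_n)$ and $W\in\cW_n$ define
\[
\cF\Phi(X)=\int_{S_n}\Phi(X')\,\psi(\tr X^{-1}X')\,dX',\qquad
\cK W(g)=\int_{F^\times}\int_{F^{n-1}}W(g\,\kappa(v,d))\,\psi(\tr\kappa(v,d))\,dv\,dd .
\]
We have $\cF\Phi(X)=\widehat\Phi(X^{-1})$, where $\widehat\Phi$ is the Fourier transform on the vector space of all symmetric matrices. Hence $\varphi(\det)\cF\Phi\in C_c^\infty(S_n)$.

For fixed $g$, the integrand of $\cK W(g)$ has compact support. Indeed, the minors of the first $j$ columns of a matrix are right $U$-invariant. For $\kappa(v,d)$ they include $\pm v_j$ if $j<n$, and $d$ if $j=n$.

\subsection{Separation of the toric part}
Let $n\geq2$. Let $U^1=\{u\in U:u_{12}=0\}$, which is a normal subgroup of $U$, and put
\[
W^1(g)=\int_{F^\times}\int_{F^{n-2}}W(g\,\kappa((0,v''),d))\,dv''\,dd .
\]
Then $\cK W(g)=\int_FW^1(gx_{12}(t))\psi(t)\,dt$.

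\begin{prop}\label{toric}
Let $n\ge2$ and $W=W_f$. There is a genuine locally constant function $f^\flat$ on $\tG_n$ such that every $\varphi(\det)f^\flat$ has compact support and
\[
W^1(g)=\int_{U^1}f^\flat(gu)\,\theta(u)\,du\qquad\text{for all }g\in\tG_n .
\]
Consequently $\cK W=W_{f^\flat}$, and $\varphi(\det)\cK W\in\cW_n$.
\end{prop}

The last assertion is clear for $n=1$.

\begin{proof}
For $\xi\in F^{n-1}$ let $\bn^*(\xi)\in U$ have last column $\tp(\xi,1)$ and no other off-diagonal entries. Every element of $U$ is uniquely a product $u''\bn^*(\xi)$ with $u''$ in the block $1,\dots,n-1$. Conjugation by $\eta(d)$ moves $u''$ to the block $2,\dots,n$ and preserves $\theta$. Hence
\begin{equation}\label{triple}
W^1(g)=\int_{F^\times}\int_{F^{n-1}}\psi(\xi_{n-1})\int_{U^1}f\bigl(g\,u\,\eta(d)\bn^*(\xi)\bigr)\,\theta(u)\,du\,d\xi\,dd ,
\end{equation}
and the integral converges absolutely. We show that $\xi$ may be restricted to a compact set that depends only on $f$.

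Choose a group $1+\mathfrak p^N$ of squares such that $f$ is right invariant under $e_n(z)$ for all $z\in1+\mathfrak p^N$. For such $z$,
\[
\eta(d)\bn^*(\xi)e_n(z)=\eta(zd)\bn^*(z\xi).
\]
So the inner integral in \eqref{triple} is invariant under the toric action $(\xi,d)\mapsto(z\xi,zd)$, and so is the measure. The average of $\psi(z\xi_{n-1})$ over $z$ vanishes once $|\xi_{n-1}|>R$, for some $R\ge1$ depending only on $N$ and $\psi$. We may therefore restrict the integral to $|\xi_{n-1}|\le R$.

Write the matrix of $h=\eta(d)\bn^*(\xi)$ as $u_0bk$, with $u_0\in U$, $b\in A_n$ and $k\in\mathrm{GL}_n(\mathfrak o_F)$. By compactness there is a non-zero ideal $\mathfrak a$, depending only on $f$, such that $f$ is right invariant under $k^{-1}x_{i,i+1}(t)k$ for all $t\in\mathfrak a$ and all $i$. For $2\le i\le n-1$, the conjugate of this element by $h$ is
\[
u_0\,x_{i,i+1}(tb_i/b_{i+1})\,u_0^{-1}\in U^1 ,
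\]
and $\theta$ takes the value $\psi(tb_i/b_{i+1})$ on it. So the inner integral in \eqref{triple} vanishes unless
\[
|b_i|\le C|b_{i+1}|\qquad(2\le i\le n-1),
\]
where $C$ depends only on $\mathfrak a$ and $\psi$.

The last $n-1$ rows of $h$ form the matrix $[\,I_{n-1}\ \ \tp\xi\,]$. Taking the maximal minors of the last row, and then of the last $n-1$ rows, we find
\[
|b_n|=\max(1,|\xi_{n-1}|)\le R,\qquad |b_2\cdots b_n|=\max(1,|\xi_1|,\dots,|\xi_{n-1}|).
\]
Thus $\xi$ is bounded, independently of $g$ and $d$.

We may therefore restrict \eqref{triple} to a compact set $\Lambda=\{\xi:|\xi_{n-1}|\le R,\ |\xi_j|\le R'\text{ for }j<n-1\}$. Put
\[
f^\flat(g)=\int_{F^\times}\int_\Lambda f\bigl(g\,\eta(d)\bn^*(\xi)\bigr)\,\psi(\xi_{n-1})\,d\xi\,dd .
\]
This function is left invariant under an open subgroup. If $\det g$ lies in a compact subset of $F^\times$ and the integrand is non-zero, then $d$ lies in a compact subset of $F^\times$. Hence $g$ lies in a compact set.
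\end{proof}

\subsection{The kernels}
For $a,p\in A_n$ put
\begin{align*}
E(a,p)&=\psi\Bigl(\sum_{i=1}^n\frac{p_i}{a_i}-\sum_{i=1}^{n-1}\frac{a_{i+1}}{p_i}\Bigr),\\
k^S(a,p)&=\prod_{i<j}\gamma(p_ia_j)\,|p_ia_j/2|^{1/2},\\
k^M(a,p)&=\prod_{i=1}^n|p_i|^{n-i}\,|a_i|^{-(n-i+1)}\,\bigl(a_ip_i,\,(-1)^{n-i+1}p_ip_{i+1}\cdots p_n\bigr).
\end{align*}
Below, $\int dp$ denotes the iterated integral over $p_n$, then $p_{n-1}$, and so on. Each step will converge absolutely.

\begin{prop}\label{kernel}
For $a\in A_n$,
\begin{align}
I(a,\cF\Phi)&=\int I(p,\Phi)\,k^S(a,p)\,E(a,p)\,dp,\label{kerS}\\
J(a,\cK W)&=\int J(p,W)\,k^M(a,p)\,E(a,p)\,dp.\label{kerM}
\end{align}
\end{prop}

Up to normalization, \eqref{kerS} is the formula of Offen \cite{Off05}. We include a proof because we need the constants.

\begin{proof}
We use induction on $n$. For $n=1$, \eqref{kerS} is the definition of $\cF$. Formula \eqref{kerM} follows from $e_1(a)e_1(p/a)=(ap,-p)\,e_1(p)$. Let $n\ge2$ and write $a=(a_1,a')$.

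\emph{The symmetric case.} The orbit of $a$ consists of the matrices $X=\tp\bn(y)\diag(a_1,C)\bn(y)$, where $y\in F^{n-1}$, $C=\tp u'a'u'$ and $u'\in U_{n-1}$. We have
\[
X^{-1}=\begin{bmatrix}a_1^{-1}+yC^{-1}\,\tp y&-yC^{-1}\\-C^{-1}\,\tp y&C^{-1}\end{bmatrix}.
\]
In the integral defining $\cF\Phi(X)$, first integrate over all entries of $X'$ except $X'_{11}=p_1$. Up to a phase, the result is a partial Fourier transform of $\Phi$ evaluated at $(p_1,-yC^{-1},C^{-1})$. Since $\det C$ is fixed, it has compact support in $(p_1,y,u')$. So in $I(a,\cF\Phi)$ we may integrate over $p_1$ last.

Fix $p_1\ne0$ and write $X'=\tp\bn(v)\diag(p_1,B)\bn(v)$. The measure on the remaining entries is $|p_1|^{n-1}dv\,dB$, and the support of $\Phi$ is compact in $(v,B)\in F^{n-1}\times S_{n-1}$. Moreover
\[
\tr X^{-1}X'=p_1/a_1+\tr C^{-1}B+p_1(y-v)C^{-1}\,\tp(y-v).
\]
Integrate against $\psi(2y_1)$ over a large lattice of $y$. By \eqref{gauss} and $C_{11}=a_2$, the last term contributes
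\[
\psi(2v_1)\,\psi(-a_2/p_1)\prod_{j\ge2}\gamma(p_1a_j)\,|2p_1/a_j|^{-1/2}.
\]
Define $\Phi_{p_1}\in C_c^\infty(S_{n-1})$ by $\Phi_{p_1}(B)=\int\Phi(\tp\bn(v)\diag(p_1,B)\bn(v))\psi(2v_1)\,dv$. We obtain
\[
I(a,\cF\Phi)=\int\psi\Bigl(\frac{p_1}{a_1}-\frac{a_2}{p_1}\Bigr)\prod_{j\ge2}\gamma(p_1a_j)|p_1a_j/2|^{1/2}\;I(a',\cF\Phi_{p_1})\,dp_1 .
\]
Since $I(p',\Phi_{p_1})=I((p_1,p'),\Phi)$, induction gives \eqref{kerS}.

\emph{The metaplectic case.} By Proposition \ref{toric}, $J(a,\cK W)=J(a,f^\flat)$. The right side is the integral of a compactly supported function on $\bar U\times U$. Integrating over $U^1$ first gives
\begin{equation}\label{fub}
J(a,\cK W)=\int_F\psi(t)\int_{\bar U}W^1\bigl(\bar u\,\tilde a\,x_{12}(t)\bigr)\,\theta(\tp\bar u)\,d\bar u\,dt .
\end{equation}
Fix $t\ne0$ and put $p_1=a_1t$. Write $\bar u=\bar\bn(y)\bar u'$, with $\bar u'$ in the block $2,\dots,n$. Then $\bar u\tilde a=\bar\bn(y)e_1(a_1)C$, where $C=\bar u'e_2(a_2)\cdots e_n(a_n)$. We have
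\begin{align*}
e_1(a_1)C\,x_{21}(t^{-1})&=\bar\bn(y')\,e_1(a_1)C,\\
e_1(a_1)C\,e_1(t)&=(t,a_1\det C)\,e_1(p_1)C .
\end{align*}
Here $\tp y'$ is the first column of $C$ divided by $p_1$, so $y'_1=a_2/p_1$. Put $B=C\kappa'(v',d')$, with $v'$ and $d'$ as in Lemma \ref{bruhat}. That lemma gives
\[
W\bigl(\bar u\,\tilde a\,\kappa((t,v''),d)\bigr)=\bigl(t,(-1)^{n-1}a_1\det B\bigr)\,\psi(\tr\kappa'(v',d'))\;W\bigl(\bar\bn(y+y')\,e_1(p_1)B\bigr).
\]
Since $t\equiv a_1p_1$ modulo squares and $(x,-x)=1$, the sign equals $(a_1p_1,(-1)^np_1\det B)$. Define
\[
W_{p_1}(B)=\bigl(a_1p_1,(-1)^np_1\det B\bigr)\int_{F^{n-1}}W\bigl(\bar\bn(y)e_1(p_1)B\bigr)\psi(y_1)\,dy .
\]
The set $\{g:g_{11}=p_1\}$ is closed, so the integrand has compact support in $(y,B)$ modulo $U_{n-1}$. Hence $W_{p_1}\in\cW_{n-1}$, and for fixed $t$ and $C$ we may interchange the integrals over $y$ and $(v'',d)$. We have $dv''dd=|t|^{n-1}dv'dd'$ and $dt=|a_1|^{-1}dp_1$. Thus \eqref{fub} becomes
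\[
J(a,\cK W)=\int|p_1|^{n-1}|a_1|^{-n}\,\psi\Bigl(\frac{p_1}{a_1}-\frac{a_2}{p_1}\Bigr)J(a',\cK W_{p_1})\,dp_1 .
\]
Since $J(p',W_{p_1})=(a_1p_1,(-1)^np_1\cdots p_n)\,J((p_1,p'),W)$, induction gives \eqref{kerM}.
\end{proof}

\subsection{Comparison of the kernels}
Put $\ell=n(n-1)/2$. Let $\varphi$ be supported in a single square class $cF^{\times2}$. Define
\begin{equation}\label{sharp}
\begin{aligned}
W^\sharp&=\varphi(\det)\,\cK W,\\
\Phi^\sharp&=\varphi(\det)\,|2|^{\ell/2}\gamma(1)^{-\ell}\,|\det|^{-(n+1)/2}\,\Gamma^{1-n}\cdot\cF\bigl((c,-\det)\,H\,\Phi\bigr).
\end{aligned}
\end{equation}
Then $W^\sharp\in\cW_n$ and $\Phi^\sharp\in C_c^\infty(S_n)$.

\begin{prop}\label{compare}
If $\Phi$ and $W$ satisfy \eqref{match}, then so do $\Phi^\sharp$ and $W^\sharp$.
\end{prop}

\begin{proof}
Put $\Pi=\prod_{i<j}(p_i,a_j)$. From $\gamma(p_ia_j)=\gamma(1)\mu(p_i)\mu(a_j)(p_i,a_j)$ we get
\[
k^S(a,p)=|2|^{-\ell/2}\gamma(1)^{\ell}\,\bigl(|\det a|^{1/2}\Gamma(a)\bigr)^{n-1}\;\Pi\;\frac{\tau(a)}{\tau(p)} .
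\]
For $k^M$ we use the three identities
\[
\prod_{i\le j}(a_i,p_j)=(\det a,\det p)\,\Pi,\qquad
\prod_{i\le j}(p_i,p_j)=(-1,\det p)H(p),\qquad
\tau(a)^{-2}=\prod_i\bigl(|a_i|\,(-1,a_i)\bigr)^{n-i}.
\]
They give
\[
k^M(a,p)=|\det a|^{-1}\,(\det a,-\det p)\,H(p)\;\Pi\;\frac{\tau(a)^2}{\tau(p)^2}.
\]
Therefore
\[
k^M(a,p)\,\tau(p)=\tau(a)\cdot|2|^{\ell/2}\gamma(1)^{-\ell}|\det a|^{-(n+1)/2}\Gamma(a)^{1-n}\cdot k^S(a,p)\,(\det a,-\det p)H(p).
\]
The functions $\det$, $\Gamma$ and $H$ are constant on orbits. Substitute $J(p,W)=\tau(p)I(p,\Phi)$ in \eqref{kerM} and compare with \eqref{kerS}. For $\det a\in cF^{\times2}$ this gives $J(a,W^\sharp)=\tau(a)I(a,\Phi^\sharp)$. For all other $a$ both sides vanish.
\end{proof}

\section{Descent and the smallest cell}

In this section $n\ge2$. We say that $\Phi$ and $f$ (or $W_f$) \emph{match} if $J(r,f)=\tau(r)I(r,\Phi)$ for all relevant $r$. Let $S_n^\circ$ and $\tG_n^\circ$ be the open sets on which at least one of $\Delta_1,\dots,\Delta_{n-1}$ is non-zero. The only relevant matrices outside $S_n^\circ$ are the $zw_n$.

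\subsection{Descent to Levi subgroups}

\begin{prop}\label{descent}
Assume Theorem \ref{main} in all sizes smaller than $n$.
\begin{enumerate}
\item Every $\Phi\in C_c^\infty(S_n^\circ)$ matches a genuine $f\in C_c^\infty(\tG_n^\circ)$, and conversely.
\item If arbitrary test functions $\Phi$ and $f$ satisfy \eqref{match}, then $J(r,f)=\tau(r)I(r,\Phi)$ for every relevant $r\in S_n^\circ$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By a partition of unity we may work on the set where $\Delta_i\neq0$, for one $i<n$. Let $V$ be the unipotent radical of type $(i,n-i)$. In $S_n$ this set is homeomorphic to $V\times S_i\times S_{n-i}$. In $\tG_n$ it is homeomorphic to the quotient of $\tp V\times\tG_i\times\tG_{n-i}\times V$ by the diagonal $\{\pm1\}$. Put
\begin{align*}
D\Phi(X',X'')&=\bigl(|\det X'|^{1/2}\Gamma(X')\bigr)^{-(n-i)}\int_V\Phi\bigl(\tp v\diag(X',X'')v\bigr)\theta(v)^2\,dv,\\
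Df(g',g'')&=\int_{V\times V}f(\tp v_1\,g'g''\,v_2)\,\theta(v_1v_2)\,dv_1dv_2 .
\end{align*}
The first map is onto $C_c^\infty(S_i)\otimes C_c^\infty(S_{n-i})$. The second is onto the tensor product of the two spaces of genuine test functions.

Unipotent elements of one block commute with the preimage of the other block. Together with \eqref{taumult}, this shows that for $r=\diag(r',r'')$,
\begin{align*}
\tau(r)I(r,\Phi)&=\bigl(\tau(r')I(r',\cdot)\otimes\tau(r'')I(r'',\cdot)\bigr)(D\Phi),\\
J(r,f)&=\bigl(J(r',\cdot)\otimes J(r'',\cdot)\bigr)(Df).
\end{align*}
For every other relevant $r$ we have $\Delta_i(r)=0$, and both integrals vanish. Now apply the hypothesis to each factor of a pure tensor.

(2) Choose $i<n$ with $\Delta_i(r)\ne0$. After multiplying $\Phi$ and $f$ by a suitable $\varphi(\Delta_i)$, we may assume that both are supported where $\Delta_i\ne0$. Subtracting a matching pair provided by the proof of (1), we may assume that $\Phi=0$. Then $J(a',\cdot)\otimes J(a'',\cdot)$ annihilates $Df$ for all diagonal $a'$ and $a''$. Apply Theorem \ref{main}(2), with the zero function on the symmetric side, in one variable and then in the other. This gives $J(r,f)=0$.
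\end{proof}

\subsection{The smallest cell}
Fix $z\in F^\times$. Put $\epsilon=(-1)^{n-1}$ and $r_b=\diag(zw_{n-1},b)$. Put $c'=\det(zw_{n-1})$ and $c=\det(zw_n)=\epsilon zc'$.

\begin{prop}\label{small}
For all $W\in\cW_n$ and $\Phi\in C_c^\infty(S_n)$,
\begin{align}
J(zw_n,W^\sharp)&=\varphi(c)\,|z|^{-1}\int_{F^\times}(\epsilon z,-b)\,J(r_b,W)\,db,\label{smallM}\\
\tau(zw_n)\,I(zw_n,\Phi^\sharp)&=\varphi(c)\,|z|^{-1}\int_{F^\times}(\epsilon z,-b)\,\tau(r_b)\,I(r_b,\Phi)\,db.\label{smallS}
\end{align}
\end{prop}

\begin{proof}
We may assume that $\varphi(c)\ne0$, so that $c$ represents the square class in \eqref{sharp}.

We have $J(zw_n,\cK W)=\cK W(\rho_n(z))$. Conjugation by $\rho_n(z)$ moves $\bn(v)$ to the last row, with $v_1$ in position $(n,n-1)$. By \eqref{rho},
\[
\rho_n(z)\eta(d)=(\epsilon z,d)\,\rho_{n-1}(z)\,e_n(\epsilon zd).
\]
The substitution $b=\epsilon zd$ gives \eqref{smallM}, because $(\epsilon z,d)=(\epsilon z,-b)$.

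For \eqref{smallS} we first compute $I(zw_n,\cF\Phi)$. The map $X\mapsto Y=X^{-1}$ sends $\cO_n$ onto the affine space
\[
\{Y=\tp Y:\ Y_{ij}=0\text{ for }i+j>n+1,\quad Y_{ij}=1\text{ for }i+j=n+1\}.
\]
Each free entry $Y_{ij}$ is $-X_{n+1-i,n+1-j}$ plus a polynomial in entries closer to the antidiagonal. So the map preserves the measures, and $\chi(X)=\psi(-\sum_{i+j=n}Y_{ij})$. Substituting $X'=zZ$ in the definition of $\cF$, we get
\[
I(zw_n,\cF\Phi)=|z|^{n(n+1)/2}\int\!\!\int\Phi(zZ)\,\psi\Bigl(\tr YZ-\sum_{i+j=n}Y_{ij}\Bigr)\,dZ\,dY .
\]
Apply Fourier inversion in the free entries of $Y$. There are $e=\lfloor(n-1)^2/4\rfloor$ of them off the diagonal, and each of these contributes $|2|^{-1}$. We obtain
\[
I(zw_n,\cF\Phi)=|2|^{-e}|z|^{n(n+1)/2}\int\Phi(zZ)\,\psi\Bigl(\sum_{i+j=n+1}Z_{ij}\Bigr)\,dZ ,
\]
where $Z$ now runs over the symmetric matrices whose upper left block $A$ of size $n-1$ lies in $\cO_{n-1}$. Write
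\[
Z=\begin{bmatrix}A&A\,\tp x\\ xA&b/z+xA\,\tp x\end{bmatrix},\qquad x\in F^{n-1}.
\]
Then $dZ=|z|^{-1}dA\,dx\,db$, and the character is $\chi(A)\psi(2x_{n-1})$. Hence
\begin{equation}\label{Fsmall}
I(zw_n,\cF\Phi)=|2|^{-e}\,|z|^{n(n+1)/2-1}\int_{F^\times}I(r_b,\Phi)\,db .
\end{equation}

Apply \eqref{Fsmall} to the function $(c,-\det)H\Phi$. Since $H(r_b)=H(zw_{n-1})(c',b)$, the multiplier takes the value
\[
(c,-c'b)H(r_b)=(\epsilon z,c')\,H(zw_{n-1})\,(\epsilon z,-b)
\]
on the orbit of $r_b$. We also have $\ell/2-e=\lfloor n/2\rfloor/2$ and $\gamma(1)^{-\ell}\Gamma(zw_n)^{1-n}=\gamma(1)^{\ell}\gamma(zw_n)^{1-n}$. Thus
\[
I(zw_n,\Phi^\sharp)=\varphi(c)\,\beta\,|z|^{-1}\int_{F^\times}(\epsilon z,-b)\,I(r_b,\Phi)\,db,
\]
where
\[
\beta=|2|^{\lfloor n/2\rfloor/2}\,\gamma(1)^\ell\,\gamma(zw_n)^{1-n}\,(\epsilon z,c')\,H(zw_{n-1}).
\]
By \eqref{taum} and $H(zw_{n-1})/\mu(c')=\Gamma(zw_{n-1})^{-1}$, which holds because $H=\Gamma/\mu(\det)$ takes the values $\pm1$, we have
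\[
\tau_n(z)\,\beta=\tau_{n-1}(z)\,|c'|^{-1/2}\,\Gamma(zw_{n-1})^{-1}=\tau(r_b).
\]
This proves \eqref{smallS}.
\end{proof}

Call a test function \emph{null} if all its relevant orbital integrals vanish.

\begin{prop}\label{generate}
The space $C_c^\infty(S_n)$ is spanned by the null functions, the functions $\Phi\in C_c^\infty(S_n^\circ)$, and the functions $\Phi^\sharp$ with $\Phi\in C_c^\infty(S_n^\circ)$ and varying $\varphi$. Likewise, $\cW_n$ is spanned by the null functions, the functions $W$ supported in $\tG_n^\circ$, and the corresponding $W^\sharp$.
\end{prop}

\begin{proof}
The span is stable under multiplication by every $\varphi(\det)$. So the quotient of $C_c^\infty(S_n)$ by the span is the space of compactly supported sections of a sheaf on $F^\times$. Suppose that it is non-zero. Then some stalk is non-zero. This gives a distribution $T\neq0$ which annihilates the span and is supported on one fibre $\det=c$.

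Since $T$ annihilates null functions, it is equivariant. Since it annihilates $C_c^\infty(S_n^\circ)$, it is supported where $\Delta_1=\dots=\Delta_{n-1}=0$. By Lemma \ref{local}(1),
\[
T=\sum_{\det(zw_n)=c}\lambda_z\,I(zw_n,\cdot),\qquad\lambda_z\in\mathbb C,
\]
and the sum is finite.

Take $\varphi$ with $\varphi(c)=1$. By \eqref{smallS}, the form $\Phi\mapsto I(zw_n,\Phi^\sharp)$ is integration against a nowhere vanishing locally constant density on the set
\[
\{X\in S_n:\text{ the upper left block of size }n-1\text{ lies in }z\cO_{n-1}\}.
\]
These sets are closed, contained in $S_n^\circ$, and disjoint for distinct $z$. Choose $\Phi$ to be the characteristic function of a small neighbourhood of a point in one of them. Then $T(\Phi^\sharp)=0$ forces the corresponding $\lambda_z$ to vanish. So $T=0$, a contradiction.

The proof for $\cW_n$ is the same. One pulls $T$ back along $f\mapsto W_f$ and uses \eqref{smallM}. The disjoint closed sets are now those on which the upper left block of size $n-1$ lies in $zw_{n-1}U_{n-1}$.
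\end{proof}

\section{Proof of the transfer}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $n$. For $n=1$ we have $I(a,\Phi)=\Phi(a)$, $J(a,f)=f(e_1(a))$ and $\tau=1$, so the theorem is clear. Let $n\ge2$, and assume the theorem in smaller sizes.

Suppose that $\Phi$ and $W$ match. We claim that $\Phi^\sharp$ and $W^\sharp$ match. They satisfy \eqref{match} by Proposition \ref{compare}. The required identity then holds at every relevant $r\in S_n^\circ$ by Proposition \ref{descent}(2). It holds at $r=zw_n$ by Proposition \ref{small}. This proves the claim.

Null functions match $0$. By Proposition \ref{descent}(1) and the claim, each of the other spanning functions in Proposition \ref{generate} also has a matching partner. Hence every test function, on either side, matches a test function on the other side. This proves (1), with the identity at all relevant $r$.

For (2), subtract from $\Phi$ a function that matches $f$. It then suffices to prove that if $I(a,\Phi)=0$ for all $a\in A_n$, then $\Phi$ is null. By Proposition \ref{descent}(2), only the integrals $I(zw_n,\Phi)$ remain to be treated.

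By \eqref{kerS}, the regular integrals of $\cF\Phi$ vanish. Proposition \ref{descent}(2) then gives
\begin{equation}\label{van}
I(r,\varphi(\det)\cF\Phi)=0\qquad\text{for all }\varphi\text{ and all relevant }r\in S_n^\circ .
\end{equation}
On the other hand, by Fourier inversion $I(zw_n,\Phi)$ is a constant multiple of
\begin{equation}\label{dual}
\int_{\mathcal C}\widehat\Phi(Y)\,\psi\Bigl(-z\sum_{i+j=n+1}Y_{ij}\Bigr)\,dY ,
\end{equation}
where
\[
\mathcal C=\{Y=\tp Y:\ Y_{ij}=0\text{ for }i+j>n+2,\quad Y_{ij}=z^{-1}\text{ for }i+j=n+2\}.
\]
This holds for all test functions on the vector space of symmetric matrices. So \eqref{dual} is equivariant for the dual action $Y\mapsto u^{-1}Y\,\tp u^{-1}$. Restrict it to invertible $Y$ and put $X=Y^{-1}$. We get an equivariant distribution $T$ on $S_n$, supported on the closed set $\{X:X^{-1}\in\mathcal C\}$.

The lower right block of size $n-1$ of every $Y\in\mathcal C$ is invertible. It follows that $\Delta_1\neq0$ on the support of $T$. By \eqref{van} and Lemma \ref{local}(2), we have $T(\varphi(\det)\cF\Phi)=0$ for all $\varphi$. It also follows that $\det Y$ is a non-constant affine function of $Y_{11}$, so the singular matrices have measure zero in $\mathcal C$. Let $\varphi$ run through the characteristic functions of compact open sets exhausting $F^\times$. By dominated convergence \eqref{dual} vanishes. Thus $I(zw_n,\Phi)=0$.
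\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{main}(2) with one of the two functions equal to zero. It shows that a test function with vanishing regular integrals is null. By Lemma \ref{local}(2), such a function is annihilated by all equivariant distributions, so its image in the coinvariants is zero. The maps $\Phi\mapsto\tau I(\cdot,\Phi)$ and $f\mapsto J(\cdot,f)$ therefore embed the two spaces of coinvariants into the space of functions on $A_n$. By Theorem \ref{main}(1) they have the same image.
\end{proof}

\end{document}
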